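# Mixed problems with a moving interface and Griffith's criterion for curved crack fronts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a plane crack of arbitrary smooth shape in a body governed by the scalar wave equation, in any dimension. The front moves so that the energy release rate equals a given toughness (Griffith's criterion). We show that smooth compatible data with a subsonic front determine a unique smooth solution for a short time. On any compact interval of existence, the front depends smoothly on the toughness.

The proof describes the singularity at the front in square-root variables. The linearized criterion is a Robin condition for waves with a $d^{-1/2}$ singularity at the front. Its symbol vanishes at glancing frequencies, but there is a weight for which the problem has a positive energy.

## Introduction

The subject of this paper is the equation of motion of a crack front. Chapter 1 fixes the notation. Chapter 2 is linear: it treats two realizations of the wave operator under a boundary condition that changes type across a moving interface. Chapter 3 uses them to solve the problem in which the interface is unknown.

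Let $Q=\mathbb T^n\times[0,\ell]$, with points $(x,z)$, where $\mathbb T^n$ is a flat torus and $n\ge1$. The physical case is $n=2$. We think of $Q$ as the upper half of a slab with a crack $\Omega(t)\subset\mathbb T^n$ in its middle plane. The part of the displacement that is odd in $z$ solves the mixed problem

$$
\begin{aligned}
\square u:=-\partial_t^2u+\Delta u&=0 &&\text{in }Q,\\
\partial_zu&=0 &&\text{on }\Omega(t)\times\{0\}\text{ and on }z=\ell,\\
u&=0 &&\text{on }(\mathbb T^n\setminus\Omega(t))\times\{0\}.
\end{aligned}\tag{0.1}
$$

Suppose that the front $\Gamma(t)=\partial\Omega(t)$ has normal speed $v$ with $|v|<1$. On the crack, $u$ then behaves like $k\,d^{1/2}$, where $d\sim(1-v^2)^{-1/2}\operatorname{dist}(x,\Gamma(t))$. The energy released per unit of new crack area is $\frac\pi4k^2$. For a running crack, Griffith's criterion is

$$
\tfrac\pi4k^2=G_c\quad\text{on }\Gamma(t),\tag{0.2}
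$$

where the toughness $G_c\in C^\infty(\mathbb T^n)$ is positive; see Freund [F90]. The question is whether (0.1)–(0.2) determine $\Omega(t)$ and $u$ from initial data.

For $n=1$, Kostrov [K66] and Eshelby [E69] found explicit formulas for $k$. For $n=2$, (0.1)–(0.2) is the model of Rice, Ben-Zion and Kim [RBK94], who computed first-order perturbations of a straight front. Perrin and Rice [PR94] applied their formula to random toughness, and Willis and Movchan [WM95] treated the corresponding perturbation problem in elasticity.

The rigorous theory mostly concerns cracks whose motion is prescribed. See Dal Maso and Larsen [DL11] and Dal Maso and Lucardesi [DLu17] for solvability, and [NS07], [CLT20] for the energy balance in two dimensions. For the coupled problem, Dal Maso, Larsen and Toader [DLT16] proved existence in two dimensions, with a priori constraints on the crack and a weak maximal dissipation condition in place of (0.2). The related debonding problem is solved in one dimension [DLN16], and its formulation in higher dimensions is studied in [LMRS23]. We know of no existence or uniqueness theorem for (0.1)–(0.2) with a general curved front. We prove both here (Theorem 3.6).

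*About Chapter 2.* Our description of the singular elements parallels Grubb's analysis of elliptic mixed problems [G15b, Sections 3.2–3.3], which builds on [G15a]. There the principal Dirichlet-to-Neumann symbol is the square root of a quadratic polynomial. Factoring this polynomial in the direction normal to the interface gives factorization index ½, and with it an exact description of the singular elements by a coefficient on the interface.

For the wave operator, this factorization is available when the interface is subsonic. The elliptic calculus no longer applies, and we work in physical space. Our weight has the same form as the Poisson extension of the inverse plus-factor; dividing by it turns a Robin condition at the front into the natural boundary condition of a weighted wave equation.

*About Chapter 3.* We regard the left side of (0.2) as a function of the motion of the front. Its derivative is the Robin operator of Chapter 2, and the Nash–Moser theorem applies.

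Several ideas are borrowed:

- The singular solutions are the weight functions of fracture mechanics [B70].
- De Silva and Roquejoffre [DR12] divide by such a solution in the linearized elliptic thin one-phase problem.
- Square-root variables are used for the thin obstacle problem in [KPS15].
- The unknown in our linearization is Alinhac's good unknown [A89].
- Donaldson [D21] used Nash–Moser theory to move the branching set of a two-valued harmonic function.

Our results concern the scalar equation, plane cracks and smooth solutions. They do not cover the Lamé system, kinking, or the arrest of part of the front.

## 1. Preliminaries

### 1.1 Regular functions

Space-time carries the Minkowski metric $\langle\cdot,\cdot\rangle$. A *motion* is a smooth family of open sets $\Omega(t)\subset\mathbb T^n$ with nonempty smooth boundaries $\Gamma(t)$, exterior normal $\nu$ and normal speed $|v|<1$. The fronts sweep out a timelike hypersurface $\Sigma\subset\mathbb R\times\mathbb T^n$. Its unit normal pointing into the crack is
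$$\mathsf n=-(v,\nu)/\alpha,\qquad \alpha=(1-v^2)^{1/2}.$$

Near $\Sigma$ we write $(t,x)=p+d\,\mathsf n(p)$ with $p\in\Sigma$. The fields $\partial_d,\partial_z$ are orthonormal, and orthogonal to the surfaces where $d$ and $z$ are constant. Derivatives in $p$ are called *tangential*. Let $J(p,d)$ be the Jacobian of $p\mapsto p+d\,\mathsf n(p)$. Then

$$
J^{1/2}\,\square\,J^{-1/2}=\partial_d^2+\partial_z^2+L,\tag{1.1}
$$

where $L$ is a tangential operator of order 2 with coefficients smooth in $(p,d)$. We set

$$
d+iz=\zeta^2=re^{i\vartheta},\qquad \zeta=\xi+i\eta,\qquad \xi,\eta\ge0,
$$

so that

$$
4r(\partial_d^2+\partial_z^2)=\Delta_\zeta,\qquad 2r\,\partial_d=\xi\partial_\xi-\eta\partial_\eta.\tag{1.2}
$$

A real function $u$ is *regular* if it has the following two properties.

- Away from $\Sigma$, it extends smoothly by even reflection across the crack and across $z=\ell$, and by odd reflection across the uncracked part of $z=0$.
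- Near $\Sigma$, it extends to a smooth function of $(p,\xi,\eta)$ that is odd in $\xi$ and even in $\eta$.

Such a function satisfies the boundary conditions in (0.1). On the crack it equals $d^{1/2}$ times a smooth function, so its trace is in the class $\mathcal E_{1/2}$ of [G15a]. We put
$$k(u)=\partial_\xi u|_{\zeta=0}.$$
On a closed time interval, motions and regular functions are by definition restrictions from a larger open interval. A *regular solution* consists of a motion and a regular function satisfying the equations in question.

**Lemma 1.1.** *1° For a regular solution of (0.1), the energy $\mathcal E(t)=\int_Q(u_t^2+|\nabla u|^2)$ of the whole slab satisfies*
$$\mathcal E(t_1)-\mathcal E(t_0)=-\int_{t_0}^{t_1}\!\!\int_{\Gamma(t)}\tfrac\pi4k^2v\,dS\,dt .$$

*2° Two regular solutions of (0.1) for the same motion on $[t_0,t_1]$ coincide if they have the same Cauchy data at $t_0$, or at $t_1$.*

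*Proof.* For a vector field $\mathsf T$ on $\mathbb R\times\mathbb T^n$, apply the divergence theorem outside the tube $r<\delta$ to
$$\mathcal J=(\mathsf Tu)\operatorname{grad}u-\tfrac12\langle\operatorname{grad}u,\operatorname{grad}u\rangle\mathsf T .$$
There is no flux through $z=0$ or $z=\ell$.

For 1°, take $\mathsf T=\partial_t$. Then $\operatorname{div}\mathcal J=0$ and $\partial_td=v/\alpha$ on $\Sigma$. Since $u=kr^{1/2}\cos(\vartheta/2)+O(r^{3/2})$, with corresponding derivative bounds,
$$\langle\mathcal J,\partial_r\rangle=\frac v\alpha\,\frac{k^2}{4r}\Big(\cos^2\tfrac\vartheta2-\tfrac12\cos\vartheta\Big)+O(1)=\frac v\alpha\,\frac{k^2}{8r}+O(1).$$
The measure on the tube is $\alpha\delta(1+O(\delta))\,d\vartheta\,dS\,dt$, with $0<\vartheta<\pi$. Letting $\delta\to0$ gives the formula for $\frac12\mathcal E$.

For 2°, let $u$ be the difference, and take $\mathsf T$ timelike with $\mathsf Td=0$ near $\Sigma$. Then $\mathsf Tu=O(r^{1/2})$ and $\partial u=O(r^{-1/2})$, so the flux through the tube is $O(\delta)$. As $|\operatorname{div}\mathcal J|\le C|\partial u|^2$, Gronwall's inequality gives $u=0$. ∎

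### 1.2 Adapted coordinates

Let a motion be given near $[T_0,T_1]$, where $T_0\le0<T_1$, and let $\Gamma_0=\Gamma(0)$. Parametrize $\Sigma$ by $p_0(\tau,y)=(\tau,x(\tau,y))$, with $y\in\Gamma_0$ and $\partial_\tau x=v\nu$.

**Lemma 1.2.** *For every $\varepsilon>0$ there is an embedding $\mathcal X_0$ of $[T_0,T_1]\times\mathbb T^n$ in space-time with the following properties. The first coordinate $\tau$ satisfies $|t-\tau|<\varepsilon$, its level sets are spacelike, and $\partial_\tau$ is timelike. In suitable collar coordinates $(y,d)$ near $\Gamma_0$, one has $\mathcal X_0=p_0+d\,\mathsf n(p_0)$.*

*Proof.* Let $\tau'$ be the time coordinate of the foot point $p$. Near $\Sigma$ its gradient is timelike, in the same cone as that of $t$, and $\tau'-t=O(d)$.

Set $\tau=t+\chi_0(d)(\tau'-t)$. Here $0\le\chi_0\le1$, $\chi_0=1$ near $0$, and both the support of $\chi_0$ and $\sup|d\,\chi_0'|$ are small. The gradient of $\tau$ is close to a convex combination of those of $t$ and $\tau'$, hence timelike.

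Future timelike fields $\mathsf T$ with $\mathsf T\tau=1$ form a convex set. We can therefore choose one that annihilates $y$ and $d$ near $\Sigma$. Its flow, started from the graph $\{\tau=0\}$ over $\mathbb T^n$, defines $\mathcal X_0$. ∎

Let $\mathcal F_0$ be the space of smooth real functions on $[0,T_1]\times\Gamma_0$ that vanish to infinite order at $\tau=0$, extended by zero. For $h$ in a small neighborhood $\mathcal U$ of $0$ in $\mathcal F_0$, the map $p_h=(\tau,x+h\nu)$ describes a new motion, with normal $\mathsf n_h$. Put
$$\mathcal X_h=\mathcal X_0+\chi_1(d)\big[(p_h+d\,\mathsf n_h)-(p_0+d\,\mathsf n_0)\big],$$
where $\chi_1$ is supported in the collar and equals 1 for $|d|\le3\varepsilon_0$.

We pull back the metric and the wave operator by $\mathcal X_h$, keeping $z$, and call them $g_h$ and $\square_h$. In these coordinates:

- the crack is fixed;
- the causal properties in Lemma 1.2 persist;
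- (1.1) holds for $|d|<3\varepsilon_0$;
- $g_h=g_0$ for $\tau\le0$.

Glue four copies of $Q$ by means of the two reflections in the definition of regularity, and use $(y,\xi,\eta)$ as coordinates near the front. This gives a closed smooth manifold $M$. The regular functions form the space $\mathcal R$ of smooth functions of $(\tau,M)$ with the indicated parities. Let $\mathcal R_0$ consist of those vanishing for $\tau\le0$, and let $\mathcal I$ denote the smooth functions that are even under both reflections.

Take $3\varepsilon_0<\ell$. Extend $r$ from $\{r<3\varepsilon_0\}$ to a time-independent element of $\mathcal I$ that is positive off the front. Choose a time-independent $\mathsf e\in\mathcal R$ that equals $\xi$ on the same set, vanishes simply on the closed uncracked part of $z=0$, and is positive elsewhere in $Q$. Then $\mathcal R=\mathsf e\,\mathcal I$. Fix a cutoff $\chi=\chi(r)$ supported in that set and equal to 1 for $r\le\varepsilon_0$.

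By (1.1)–(1.2), the operator $P_h=4r\,\square_h$ has smooth coefficients on $M$ and preserves $\mathcal R$. Near the front,

$$
P_h=J^{-1/2}(\Delta_\zeta+4rL)J^{1/2}.\tag{1.3}
$$

### 1.3 Tame maps

We write $\|\cdot\|_N$ for $C^N$ norms and use the terminology of Hamilton [H82]. Smooth functions on a compact manifold with boundary form a tame Fréchet space, and so do those vanishing to infinite order at the boundary [H82, II.1.3]. Cutoffs and symmetrization show that $\mathcal F_0$ and $\mathcal R_0$ are tame as well. Nonlinear differential operators, restrictions and compositions are smooth tame maps. We need two further facts.

**(H1)** If a smooth tame family of linear maps is invertible, and the inverses satisfy tame estimates locally uniformly in the parameter, then the inverses form a smooth tame family [H82, I.5.3.1, II.3.1.1]. The continuity required there follows from the resolvent identity.

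**(H2)** Let $\Phi$ be a smooth tame map between open subsets of tame Fréchet spaces. If $\Phi'(h)$ is invertible for all $h$, with a smooth tame family of inverses, then $\Phi$ is locally invertible with smooth tame inverses [H82, III.1.1.1].

## 2. Two realizations of the wave operator

### 2.1 Factorization at a straight front

Consider a straight front moving at constant speed in a half-space. In its rest frame, $J=1$ and $L=-\partial_\tau^2+\Delta_y$. On the mode $e^{\lambda\tau+i\rho\cdot y}$ with $\operatorname{Re}\lambda>0$, the operator $L$ acts as $-\varkappa^2$, where $\varkappa=(\lambda^2+|\rho|^2)^{1/2}$ has positive real part. With $\sigma$ dual to $d$, the Dirichlet-to-Neumann symbol is

$$
-(\varkappa^2+\sigma^2)^{1/2}=-(\varkappa+i\sigma)^{1/2}(\varkappa-i\sigma)^{1/2},\tag{2.1}
$$

as in [G15b, (3.16)].

The inverse of the plus-factor is the Fourier transform of $\pi^{-1/2}d_+^{-1/2}e^{-\varkappa d}$. Multiplying it by (2.1) leaves the minus-factor, which is the transform of a distribution supported in $d\le0$. Hence the Poisson extension of $d_+^{-1/2}e^{-\varkappa d}$ satisfies both mixed boundary conditions. It is the function below, which we need for arbitrary $\varkappa$.

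**Lemma 2.1.** *For $\varkappa\in\mathbb C$, the function $E_\varkappa=\xi r^{-1}e^{-\varkappa r}$ satisfies $(\partial_d^2+\partial_z^2)E_\varkappa=\varkappa^2E_\varkappa$ for $r>0$, and*

$$
E_\varkappa=\xi/r-\varkappa\,\xi+O(r^{3/2}).\tag{2.2}
$$

*Proof.* The function $E_0=r^{-1/2}\cos(\vartheta/2)$ is harmonic and $\partial_rE_0=-E_0/2r$. Hence $(\partial_d^2+\partial_z^2)(E_0F(r))=E_0F''(r)$ for every $F$. The expansion is clear. ∎

By (2.2), the operator taking the coefficient of $\xi/r$ to the coefficient of $\xi$ has symbol $-\varkappa$. It vanishes at $\lambda=\pm i|\rho|$. For a curved front we shall therefore invert it by an energy method.

### 2.2 The singular elements

Put $S=\chi J^{-1/2}E_0$. A *singular element* is a function

$$
W=\psi S+w,\qquad\psi\in\mathcal F_0,\quad w\in\mathcal R_0 .
$$

Its two traces on the front are
$$\gamma_0W=\psi,\qquad\gamma_1W=k(w).$$
We compute $P_hW$ off the front. Near the front, (1.3) gives $P_h(\psi S)=4J^{-1/2}\xi L\psi$. Thus $P_hW$ extends to an element of $\mathcal R_0$.

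Let $h\in\mathcal U$, $f\in\mathcal R_0$, and let $\beta$ be a smooth real function on $[0,T_1]\times\Gamma_0$. Set
$$a_N=1+\|h\|_{N+c}+\|\beta\|_{N+c},\qquad \mathcal T_N=\|f\|_{N+c}+a_N\|f\|_c .$$
We fix $c$ so large that all coefficients occurring below have $C^{N+2}$ norms $O(a_N)$. Constants may depend on $N$ and on a bound for $a_0$. Interpolation gives

$$
a_i\mathcal T_{N-i}\le C\mathcal T_N,\qquad0\le i\le N.\tag{2.3}
$$

A family of derivatives of a function is called *controlled* if those of order $N$ have $L^2$ norm at most $C\mathcal T_{N+c'}$, with $c'$ independent of $N$. By (2.3), multiplication by a coefficient preserves this property.

The next lemma plays the role of the description of the domain in [G15b, Theorem 3.4 and Corollary 3.6].

**Lemma 2.2.** *Suppose that $P_hW=f$ on $0<r<\varepsilon_0$, that $W$ is odd in $\xi$ and even in $\eta$, and that $W=0$ for $\tau\le0$. Suppose that the tangential derivatives of $|\zeta|W$ are controlled in $L^2(d\xi\,d\eta\,dy\,d\tau)$. Then $W=\psi S+w$ on $r<\varepsilon_0/2$, where $\psi$ and $w$ are smooth and all their derivatives are controlled.*

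*Proof.* Let $\widetilde W=J^{1/2}W$. On the punctured disc,
$$\Delta_\zeta\widetilde W=R,\qquad R=J^{1/2}f-4rL\widetilde W,$$
and the tangential derivatives of $R$ are controlled in $L^2$. Solve $\Delta_\zeta w_1=R$ on the full disc with zero boundary values, treating $(\tau,y)$ as parameters. Then $w_1$ has the same parities, and its tangential derivatives are controlled with values in $H^2_\zeta$.

The difference $\widetilde W-w_1$ is harmonic on the punctured disc and is square integrable after multiplication by $|\zeta|$. This excludes poles of order at least 2. The parities exclude $\log|\zeta|$ and $\operatorname{Im}\zeta^{-1}$. So the difference is $\psi\operatorname{Re}\zeta^{-1}=\psi E_0$ plus a function harmonic on the full disc.

The modulus of $\psi$, and the $H^2$ norm of the harmonic part on a smaller disc, are bounded by the weighted $L^2$ norm of the difference. The decomposition commutes with tangential derivatives. Hence all derivatives of $\psi$ are controlled. So are the derivatives of $\widetilde w=\widetilde W-\psi E_0$ that involve at most two differentiations in $\zeta$.

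On the full disc we now have
$$\Delta_\zeta\widetilde w=J^{1/2}f-4\xi L\psi-4rL\widetilde w .$$
Interior estimates for $\Delta_\zeta$ bound a derivative of $\widetilde w$ with $j+2$ differentiations in $\zeta$ by derivatives with at most $j$ such differentiations and no larger total order. Terms where derivatives fall on coefficients are handled by (2.3). Induction on $j$, on slightly shrinking discs, controls all derivatives with the same $c'$. Put $w=J^{-1/2}\widetilde w$. ∎

### 2.3 Solvability and tame estimates

**Theorem 2.3.** *Let $h\in\mathcal U$, $f\in\mathcal R_0$, $\varphi\in\mathcal F_0$, and let $\beta$ be smooth and real.*

*1° There is a unique $w\in\mathcal R_0$ with $P_hw=f$.*

*2° There is a unique singular element $W=\psi S+w$ with*

$$
P_hW=f,\qquad\gamma_1W+\beta\gamma_0W=\varphi.\tag{2.4}
$$

*For a fixed $c$, and with $\psi=\varphi=\beta=0$ in case 1°,*

$$
\|\psi\|_N+\|w\|_N\le C\big(\|f\|_{N+c}+\|\varphi\|_{N+c}+a_N(\|f\|_c+\|\varphi\|_c)\big).\tag{2.5}
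$$

*If the data vanish for $\tau\le\tau_0$, so does the solution.*

*Proof.* Subtracting $\varphi\chi\xi$ reduces case 2° to $\varphi=0$. We treat the two cases together, and write $W=w$ in case 1°.

*Step 1. The weak formulation.* Define
$$
\begin{aligned}
m_0&=\mathsf e, & m&=m_0\exp(-\tfrac12\chi\log J) &&\text{in case 1°},\\
m_0&=\mathsf e/r, & m&=m_0\exp\big(-\chi(\tfrac12\log J+\beta r)\big) &&\text{in case 2°}.
\end{aligned}
$$
Near the front, $m=J^{-1/2}\xi$ and $m=J^{-1/2}E_\beta$, respectively. By (1.1) and Lemma 2.1, the quotient $V=\square_hm/m$ equals
$$L1\qquad\text{and}\qquad\beta^2+e^{\beta r}L(e^{-\beta r}),$$
respectively, there. Away from the front, $m$ and $\square_hm$ are regular. Thus $V\in\mathcal I$.

If $W$ is regular in case 1°, or a singular element in case 2°, then $\phi=W/m$ belongs to $\mathcal I$, and
$$m\,\square_hW=\operatorname{div}(m^2\operatorname{grad}\phi)+Vm^2\phi .$$
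Multiply by a function $\theta\in\mathcal I$ vanishing near $\tau=T_1$, and integrate over $Q$ and time, outside the tube $r<\delta$. The faces $z=0,\ell$ contribute nothing, since $m=0$ or $\partial_z\phi=0$ there. In case 1° the contribution of the tube tends to zero.

In case 2°, near the front,
$$\phi=e^{\beta r}\big(\psi+rJ^{1/2}w/\xi\big),\qquad m^2=r^{-1}\cos^2(\vartheta/2)\,(1+O(r)).$$
Thus $\partial_r\phi\to\gamma_1W+\beta\gamma_0W$ as $r\to0$. The contribution of the tube tends to
$$-\frac\pi2\int_\Sigma(\gamma_1W+\beta\gamma_0W)\,\theta .$$

Within these classes of functions, both problems are therefore equivalent to

$$
\iint\big(A(\partial\phi,\partial\theta)+B\phi\theta\big)\,d\mu\,d\tau=\iint F\theta\,d\mu\,d\tau\quad\text{for all }\theta.\tag{2.6}
$$

Here $\partial=(\partial_\tau,\nabla_{x,z})$ refers to the fixed coordinates on $Q$, $d\mu=m_0^2\,dx\,dz$, and
$$A=\Big(\frac m{m_0}\Big)^2|g_h|^{1/2}g_h^{-1},\qquad B=-\Big(\frac m{m_0}\Big)^2|g_h|^{1/2}V,\qquad F=-\frac m{m_0}|g_h|^{1/2}\frac f{4rm_0}.$$
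The components of $A$, and $B$, are smooth on $M$. The function $F$ is smooth in case 2°. In case 1° it is $r^{-1}$ times a smooth function, and hence still lies in $L^2(\mu)$.

*Step 2. The energy inequality.* Let $\mathcal V$ be the completion of the time-independent elements of $\mathcal I$ in the norm $(\int(|\nabla\phi|^2+\phi^2)\,d\mu)^{1/2}$. This norm is finite, since $\nabla\phi$ is bounded and $m_0^2$ is integrable.

The slices are spacelike, so $A^{00}<0$. The field $\partial_\tau$ is timelike, so the spatial block $(A^{ij})$ is positive definite. Both statements hold uniformly.

Allow an additional term $\iint G\cdot\partial\theta\,d\mu\,d\tau$ on the right of (2.6), with $G=0$ for $\tau\le0$. Suppose that $\phi$ is a smooth $\mathcal V$-valued solution vanishing for $\tau\le0$. Integrate by parts in $\tau$ to remove $\partial_\tau$ from $\theta$, and test with $\partial_\tau\phi$ at each time. The top-order terms containing $A^{0j}$ cancel. This leaves the time derivative of
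$$\tfrac12\int\big(-A^{00}\phi_\tau^2+A^{ij}\partial_i\phi\,\partial_j\phi\big)\,d\mu,$$
together with terms bounded by the energy. In the term with the spatial part of $G$, integrate once more by parts in $\tau$. Gronwall's inequality gives

$$
\|\phi(\tau)\|_{\mathcal V}+\|\partial_\tau\phi(\tau)\|_{L^2(\mu)}\le C\int_0^\tau\big(\|F\|_{L^2(\mu)}+\|\partial_\tau G\|_{L^2(\mu)}\big).\tag{2.7}
$$

No integration by parts in space has been used. Uniqueness and the last assertion of the theorem follow from (2.7).

*Step 3. Existence and tangential estimates.* Let $Z$ range over $\partial_\tau$ and the fields $\chi Y$, where $Y$ runs through a finite spanning family of vector fields on $\Gamma_0$. These fields preserve $\mathcal I$, annihilate $m_0$ and $r$, and have smooth divergence with respect to $\mu$.

Apply a product $Z^I$ of length $N$ to (2.6). Then $Z^I\phi$ satisfies the same equation with new sources $F_I,G_I$. They are linear combinations, with fixed coefficients, of terms $Z^{I'}F$ with $|I'|\le N$ and, in $F_I$ and $G_I$, of terms
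$$(Z^{I'}A\text{ or }Z^{I'}B)\cdot(\partial Z^{I''}\phi\text{ or }Z^{I''}\phi),\qquad |I'|+|I''|\le N,\quad|I''|<N .$$
The terms $Z^{I'}F$ occur only in $F_I$.

Let $\mathcal E_N(\tau)$ be the sum of the left sides of (2.7) for all $Z^I\phi$ with $|I|\le N$. The terms of highest order in $\partial_\tau G_I$ are $O(\mathcal E_N)$. Thus
$$\mathcal E_N(\tau)\le C\Big(\mathcal T_N+\sum_{i=1}^Na_i\sup\mathcal E_{N-i}+\int_0^\tau\mathcal E_N\Big).$$
By Gronwall's inequality, (2.3) and induction,

$$
\sup\mathcal E_N\le C\mathcal T_N.\tag{2.8}
$$

To construct a solution, use Galerkin's method in $\mathcal V$. The approximate solutions satisfy the above estimates with $Z=\partial_\tau$ alone, to all orders. A weak limit is a smooth $\mathcal V$-valued solution of (2.6) vanishing for $\tau\le0$.

The flows of the fields $\chi Y$ act boundedly on $\mathcal V$. Difference quotients along them satisfy equations to which (2.7) applies, with uniformly bounded sources, because all time derivatives are already available. By induction on the number of these fields, every $Z^I\phi$ is a smooth $\mathcal V$-valued function. This justifies (2.8).

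*Step 4. Regularity.* Put $W=m\phi$. On compact subsets of $M$ disjoint from the front, multiplication by $m$ maps $\mathcal V$ boundedly into $H^1$. Near the zero set of $\mathsf e$, this is Hardy's inequality. Every regular test function supported away from the front has the form $m\theta$. Hence (2.6) and the parities give $P_hW=f$ there.

By (2.8), the time derivatives of $W$ are controlled in $H^1$ on such sets. The spatial part of $\square_h$ is elliptic. Moving the terms containing $\partial_\tau$ to the right side, we control all derivatives of $W$ there by induction on the number of spatial differentiations, as in Lemma 2.2.

Near the front, $dx\,dz$ is comparable to $|\zeta|^2\,d\xi\,d\eta\,dy$. So (2.8) verifies the hypothesis of Lemma 2.2. Consequently $W$ is a singular element, and Sobolev's inequality gives (2.5) after increasing $c$.

In case 1°, a nonzero $\psi$ would give $|\partial_r\phi|\sim|\psi|r^{-2}$. This is not square integrable for $d\mu=\xi^2\,dx\,dz$, so $\psi=0$. In case 2°, Step 1 shows that $\gamma_1W+\beta\gamma_0W=0$. ∎

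The proof applies equally with another initial time, or with time reversed.

## 3. Griffith's criterion

### 3.1 Admissible data

**Definition 3.1.** The data $(\Omega(0),u_0,u_1)$ are *admissible* if they are the initial values of a motion and a regular function $u_*$, defined near $t=0$, such that $\square u_*$ and $\frac\pi4k(u_*)^2-G_c$ vanish to infinite order at $t=0$.

These are the compatibility conditions of the problem. They are necessary for the existence of a regular solution. They restrict neither the shape nor the subsonic speed of the initial front.

**Lemma 3.2.** *1° Every motion defined near $t=0$ occurs in Definition 3.1 for some data. The data remain admissible when one adds smooth functions that have the required parities and vanish to infinite order at $\Gamma(0)$.*

*2° Admissible data determine the Taylor series of the motion at $t=0$.*

*Proof.* 1° Solve $(\Delta_\zeta+4rL)\widetilde u=0$ by a formal series in $(\xi,\eta)$ with coefficients in $C^\infty(\Sigma)$, starting with $2(G_c/\pi)^{1/2}\xi$. This is possible because $\Delta_\zeta$ is surjective on polynomials with the given parities. Borel's lemma and a cutoff give a regular $u$ satisfying (0.2), with $P_0u$ vanishing to infinite order at the front.

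Use $t$ as the time coordinate on the product of an interval with $M$. The coefficient of $\partial_t^2$ in $P_0$ is $-4r$. So the Taylor coefficients at $t=0$ of a solution of $P_0w=-P_0u$ are found from its Cauchy data by differentiations and divisions by $r$. If those data vanish to infinite order at the front, all the coefficients do. Realize them by Borel's lemma and put $u_*=u+w$. The same argument, with right side zero, proves the second assertion.

2° The function $(u_*|_{z=0})^2$ is smooth on the closed cracked region in space-time and equals $k^2d+O(d^2)$. Since $k\ne0$ at $t=0$, it is a defining function for $\Sigma$ near that time. Its time derivatives at $t=0$ are determined in $\Omega(0)$ by the data and the wave equation, hence on $\overline{\Omega(0)}$ by continuity. The implicit function theorem gives the claim. ∎

**Lemma 3.3.** *Let a motion and a regular $u_*$ be given near $[0,T]$, $T\ge0$, with $\square u_*$ vanishing to infinite order at $t=0$. Then (0.1) has a regular solution $u^0$ near $[0,T]$ for this motion, and $u^0-u_*$ vanishes to infinite order at $t=0$.*

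*Proof.* Use Lemma 1.2 on $[-3\varepsilon,T+3\varepsilon]$. The functions $f_\pm=1_{\{\pm t>0\}}P_0u_*$ are regular and vanish for $\pm\tau\le-\varepsilon$. Theorem 2.3 1°, forward and backward in time, gives solutions of $P_0w_\pm=f_\pm$ vanishing there too. They vanish near $t=\mp2\varepsilon$, so Lemma 1.1 2° gives $w_\pm=0$ for $\pm t\le0$. Take $u^0=u_*-w_+-w_-$. ∎

### 3.2 The linearized energy release rate

Fix admissible data and a corresponding solution $u^0$ of (0.1) near $[0,T]$, with $k(u^0)\neq0$ on $[0,T]$. By Lemma 3.3, this is always available with $T=0$. Choose adapted coordinates on $[-3\varepsilon,T_1]$, where $T_1=T+3\varepsilon$ and $\varepsilon$ is so small that $k(u^0)\ne0$ throughout.

For $h\in\mathcal U$ we have $P_hu^0\in\mathcal R_0$. Define
$$u_h=u^0-P_h^{-1}(P_hu^0),$$
where $P_h^{-1}$ is the inverse on $\mathcal R_0$ from Theorem 2.3 1°.

Transported by $\mathcal X_h$, this is a regular solution of (0.1) for the motion $p_h$ on $-2\varepsilon\le t\le T+\varepsilon$, after shrinking $\mathcal U$. It agrees with $u^0$ near $t=-2\varepsilon$, and the two motions agree for $t\le0$. By Lemma 1.1 2°, it has the given Cauchy data at $t=0$.

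Since $t=\tau$ on the front, Griffith's criterion holds at the times where

$$
\Phi(h):=\tfrac\pi4k(u_h)^2-G_c\circ p_h\tag{3.1}
$$

vanishes. Admissibility gives $\Phi(h)\in\mathcal F_0$. By (2.5) and (H1), the maps $h\mapsto u_h$ and $\Phi$ are smooth tame. We shrink $\mathcal U$ so that $k(u_h)$ has no zeros.

**Proposition 3.4.** *There are functions $\beta_h$ and $b_h$ on the front, smooth tame in $h$, with $b_h$ nowhere zero, such that*

$$
\Phi'(h)\dot h=\tfrac\pi2\,k(u_h)\,\big(\gamma_1W+\beta_h\gamma_0W\big).\tag{3.2}
$$

*Here $W$ is the unique singular element with $P_hW=0$ and $\gamma_0W=b_h\dot h$.*

*Proof.* Uniqueness of $W$ follows from Theorem 2.3 1°. Write $u=u_h$ and $k=k(u_h)$, and let dots denote derivatives in the direction $\dot h$. Put $X=(D\mathcal X_h)^{-1}\dot{\mathcal X}_h$.

As $\square_h$ is a pullback, its variation is $X\square_h-\square_hX$. Differentiating $\square_hu_h=0$ therefore shows that
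$$W=\dot u-Xu$$
satisfies $\square_hW=0$ off the front. It vanishes for $\tau\le0$, and $\dot u\in\mathcal R_0$.

Near the front, write $X=\omega\,\partial_d+X'$ with $X'$ tangential. Since $\langle\dot{\mathsf n}_h,\mathsf n_h\rangle=0$,
$$\omega=\langle\dot p_h+d\,\dot{\mathsf n}_h,\mathsf n_h\rangle=\langle(0,\nu),\mathsf n_h\rangle\,\dot h .$$
This is independent of $d$, and the factor of $\dot h$ has no zeros. At $d=0$, the field $X'$ is $\dot h$ times a field depending only on $h$. The function $X'u$ is regular near the front, with $k(X'u)=X'k$.

We claim that, near the front,

$$
\partial_du=\tfrac12kS+w_0,\qquad w_0\text{ regular}.\tag{3.3}
$$

By (1.3), $\widetilde u=J^{1/2}u$ satisfies $\partial_\zeta\partial_{\bar\zeta}\widetilde u=-\zeta\bar\zeta L\widetilde u$. So its Taylor series contains no terms $\zeta\bar\zeta^{\,j}$ with $j\ge1$. The coefficient of $\zeta$ is $k/2$. Hence the Taylor series of $\partial_\zeta\widetilde u-k/2$ is divisible by $\zeta$.

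The quotient by $\zeta$ is then smooth, by Borel's lemma and because a function vanishing to infinite order at $\zeta=0$ can be divided by $\zeta$. It follows that
$$\partial_d\widetilde u=\operatorname{Re}(\zeta^{-1}\partial_\zeta\widetilde u)=\tfrac12kE_0+\text{a regular function},$$
which proves (3.3).

Moreover, $k(w_0)$ is the coefficient of $\xi^3$ in the smooth function $r\partial_du-\frac12kJ^{-1/2}\xi$. It is thus a differential expression in $u$ and $h$ at the front, and is smooth tame in $h$.

We conclude that $W$ is a singular element, with
$$\gamma_0W=-\tfrac12k\omega=:b_h\dot h,\qquad\gamma_1W=k(\dot u)-\omega\,k(w_0)-X'k .$$
Finally,
$$\Phi'(h)\dot h=\tfrac\pi2k\,k(\dot u)-(\nu\cdot\nabla G_c)\,\dot h .$$
After substitution for $k(\dot u)$, every term other than $\frac\pi2k\gamma_1W$ is a multiple of $\dot h$, and hence of $\gamma_0W$. This gives (3.2). ∎

**Theorem 3.5.** *The map $\Phi$ is a diffeomorphism from a neighborhood of $0$ in $\mathcal F_0$ onto a convex neighborhood of $\Phi(0)$, with smooth tame inverse. If two functions in the latter neighborhood agree for $\tau\le\tau_0$, so do their inverse images.*

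*Proof.* Given $\varphi\in\mathcal F_0$, solve (2.4) with $f=0$, $\beta=\beta_h$ and boundary value $2\varphi/(\pi k(u_h))$. Put $\dot h=\gamma_0W/b_h$. Proposition 3.4 gives $\Phi'(h)\dot h=\varphi$. The uniqueness in Theorem 2.3 2° shows that $\Phi'(h)$ is injective.

By (2.5), the inverses satisfy tame estimates. So (H1) and (H2) apply.

For $\varphi_\lambda=\varphi_0+\lambda(\varphi_1-\varphi_0)$, we have
$$\Phi^{-1}(\varphi_1)-\Phi^{-1}(\varphi_0)=\int_0^1\Phi'\big(\Phi^{-1}(\varphi_\lambda)\big)^{-1}(\varphi_1-\varphi_0)\,d\lambda .$$
The last assertion now follows from that of Theorem 2.3. ∎

### 3.3 Existence and uniqueness

**Theorem 3.6.** *Let $n\ge1$, let $G_c\in C^\infty(\mathbb T^n)$ be positive, and let $(\Omega(0),u_0,u_1)$ be admissible.*

*1° There is a $\delta>0$ such that (0.1)–(0.2) has a regular solution on $[0,\delta]$ with these initial values. If the initial speed of the front is positive, then $0<v<1$ on a possibly smaller interval, so that the crack grows.*

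*2° Two regular solutions with these initial values coincide on their common interval of definition.*

*Proof.* Use Section 3.2 with $T=0$. Let $\chi_2\in C^\infty(\mathbb R)$ equal 1 on $(-\infty,1]$ and 0 on $[2,\infty)$. For each $\varphi\in\mathcal F_0$, the function $\chi_2(\tau/\delta)\varphi$ tends to zero in $\mathcal F_0$ as $\delta\to0$, because $\varphi$ vanishes to infinite order at $\tau=0$.

1° For small $\delta<\varepsilon$, Theorem 3.5 gives an $h$ with
$$\Phi(h)=(1-\chi_2(\tau/\delta))\,\Phi(0).$$
The right side vanishes for $\tau\le\delta$. Thus the motion $p_h$ and the transported function $u_h$ solve (0.1)–(0.2) on $[0,\delta]$. The statement about $v$ follows by continuity.

2° Take the motion of the first solution as the reference motion. By Lemma 1.1 2°, $\Phi(0)=0$ for small $\tau$. For small times, the second motion is a normal graph $p_h$ over the first. By Lemma 3.2 2°, $h$ vanishes to infinite order at $\tau=0$.

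For small $\delta$, the function $h_\delta=\chi_2(\tau/\delta)h$ lies in the neighborhood of Theorem 3.5. By Lemma 1.1 2°, the transported $u_{h_\delta}$ is the second solution for $0\le t\le\delta$. Hence $\Phi(h_\delta)=0=\Phi(0)$ on $[0,\delta]$.

Theorem 3.5 gives $h_\delta=0$ there. So the motions agree on $[0,\delta]$, and by Lemma 1.1 2° the displacements agree too. Restarting at the last time up to which the solutions agree proves the claim on their whole common interval. ∎

In Theorem 3.5 the time interval need not be short. This gives stability with respect to the material ahead of the crack.

**Theorem 3.7.** *Suppose that (0.1)–(0.2) has a regular solution on $[0,T]$. Let $q\in C^\infty(\mathbb T^n)$ vanish on $\Omega(0)$ and be sufficiently small in the $C^\infty$ topology. Then the problem with toughness $G_c+q$ and the same initial values has a unique regular solution on $[0,T]$. Its front is a normal graph over the given one and depends smoothly on $q$.*

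*Proof.* Use Lemma 3.3 and Section 3.2 with the given motion and the given $T$. Then $\Phi(0)=0$ on $[0,T]$, by Lemma 1.1 2°.

The functions $q$ under consideration form a tame space, and $\Phi_q(h)=\Phi(h)-q\circ p_h$ belongs to $\mathcal F_0$. Its derivative in $h$ has the form (3.2), with a modified $\beta_h$. The map
$$(h,q)\mapsto(\Phi_q(h),q)$$
thus has a triangular derivative with a smooth tame inverse. By (H2), the equation $\Phi_q(h)=\Phi(0)$ has a solution $h$ depending smoothly on small $q$. Its right side vanishes on $[0,T]$. Uniqueness is Theorem 3.6 2°. ∎

**Remark 3.8.** For the straight front of Section 2.1 with constant $k$, formula (2.2) gives $\gamma_1W=-\varkappa\gamma_0W$. The relative variation of the energy release rate is then $-\varkappa$ times the advance of the front, measured in its rest frame. This is the first-order formula of [RBK94]. Theorem 3.7 shows that, around any regular solution, expansions of the front in a small variation of the toughness are asymptotic to every order on compact time intervals.
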